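\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\emptyset}{\varnothing}
\def\Pr{\mathop{\mathbf{Pr}}\nolimits}
\def\Ex{\mathop{\mathbf{E}}\nolimits}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\odd}{odd}
\DeclareMathOperator{\Gap}{Gap}
\newcommand{\I}{\mathbb{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Tmix}{T_{\mathrm{mix}}}
\newcommand{\DTV}{d_{\mathrm{TV}}}
\newcommand{\KL}[2]{D_{\mathrm{KL}}\left(#1\parallel#2\right)}

\title{Near-linear mixing of Swendsen-Wang dynamics for every ferromagnetic Ising model}
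\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the mixing time of Swendsen-Wang dynamics for ferromagnetic Ising models with consistent external fields, on an arbitrary graph with $n$ vertices and $m$ edges. We prove:
\begin{enumerate}
\item relaxation time $O(n\log^3 n)$ and mixing time $O(n\log^7 n)$, uniformly in the couplings and the fields; without fields, the best earlier bounds were $O(nm)$ and $O(nm^2)$;
\item mixing time $O(\log^2 n)$ if the fields are bounded away from $1$, with no condition on the degrees or the couplings.
\end{enumerate}
The bound $O(n^{1/4})$ conjectured by Peres remains open.
\end{abstract}

\maketitle

\section{Introduction}

Let $G=(V,E)$ be a simple graph with $n\ge2$ vertices and $m\ge1$ edges. A \emph{ferromagnetic Ising model with consistent fields} on $G$ has a parameter $\beta_e>1$ on each edge and a parameter $\lambda_v\in(0,1]$ on each vertex. Its Gibbs distribution is
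\[
\mu(\sigma)\propto\prod_{e=uv\in E}\beta_e^{\I[\sigma_u=\sigma_v]}\prod_{v\in V}\lambda_v^{\sigma_v},\qquad\sigma\in\{0,1\}^V.
\]
The \emph{zero-field} case is $\lambda_v=1$ for all $v$.

Swendsen-Wang dynamics \cite{SW87}, in the form that allows fields \cite{PJG17,FGW23}, updates all spins at once. From $\sigma$, it keeps each monochromatic edge $e$ independently with probability $1-1/\beta_e$. Each connected component $C$ of the kept edges then independently receives spin $1$ or $0$, with odds $\prod_{v\in C}\lambda_v$ to $1$. We write $P$ for the transition matrix and $\Gap(P)$ for its spectral gap. The \emph{relaxation time} is $1/\Gap(P)$, and the \emph{mixing time} is
\[
\Tmix(P,\epsilon)=\max_{\sigma}\min\{t\mid\DTV(P^t(\sigma,\cdot),\mu)\le\epsilon\},\qquad 0<\epsilon<1.
\]

On the complete graph at the critical temperature, the mixing time is $\Theta(n^{1/4})$ \cite{LNNP14}. Peres conjectured that no zero-field model is slower. The first polynomial bound for all graphs is due to Guo and Jerrum \cite{GJ18}. Feng, Guo and Wang \cite{FGW23} extended it to consistent fields. For constant couplings their bound is $O(N^4m^2(m+\log\frac1\epsilon))$, where $N=\min\{n,1/(1-\max_v\lambda_v)\}$. Recently Feng, Guo and Zhang \cite{FGZ26} proved that the edge-flipping dynamics of the zero-field random cluster model mixes in $O(nm\log\frac m\epsilon)$ steps. With Ullrich's comparison \cite{Ull14}, this gives Swendsen-Wang dynamics relaxation time $O(nm)$ and mixing time $O(nm(m+\log\frac1\epsilon))$ at constant $\beta$. To our knowledge these were the best bounds on general graphs.

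Our main result is a near-linear bound that does not depend on $m$ or on the parameters.

\begin{theorem}\label{thm:main}
For every ferromagnetic Ising model with consistent fields on $n$ vertices, Swendsen-Wang dynamics satisfies
\[
\frac1{\Gap(P)}=O(n\log^3n)\qquad\text{and}\qquad\Tmix(P,\epsilon)=O\Big(n\log^7n+n\log^3n\,\log\frac1\epsilon\Big).
\]
The hidden constants are absolute.
\end{theorem}

The earlier bounds pass through a chain that updates one edge at a time, which costs a factor $m$. We use a global move instead. In the coupling of Grimmett and Janson \cite{GJ09}, a random cluster configuration is the union of a random even subgraph and an independent percolation. Our move resamples the percolation.

The first ingredient compares this move with Swendsen-Wang dynamics (Section~\ref{sec:perc}). We prove a Poincar\'e inequality for percolation that counts each pair of adjacent clusters once, however many edges join them. It rests on the exploration martingales of Aizenman, Kesten and Newman \cite{AKN87}. The device of exploring a cluster before and after other clusters are revealed is taken from Hutchcroft \cite{Hut22}.

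The second ingredient controls the even subgraph (Section~\ref{sec:gap}). Following Jerrum and Sinclair \cite{JS93}, and most closely \cite{FGZ26}, we unwind the cycles in the symmetric difference of two independent samples. The new point is that all unwindings starting from a given vertex are dominated by a single exploration martingale. Summing over the $n$ starting vertices gives the spectral gap.

The gap alone would leave a further factor of at least $n$ in the mixing time. The third ingredient removes it (Section~\ref{sec:mix}). By a coding argument, we show that a set of measure $e^{-k}$ is left at rate $k/n$, up to logarithmic factors.

Much faster mixing is possible when $\lambda_v\le1-\delta$ for all $v$. For bounded degree and constant couplings, \cite{FGW23} proved the bound $O(n\log n)$, conjectured $O(\log n)$, and asked whether the degree bound can be dropped. Chen, Ju, Miao, Yin and Zhang \cite{CJM26} proved the conjecture with the bound $O((\beta\Delta)^{4/\delta^2}\log n)$, where $\Delta$ is the maximum degree. Our second result needs no degree bound and is polynomial in $1/\delta$.

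\begin{theorem}\label{thm:field}
Let $0<\delta<1$. Suppose $\lambda_v\le1-\delta$ for all $v$, and let $\Delta_\beta=\max_v\sum_{e\ni v}\log\beta_e$. Then
\[
\Tmix(P,\epsilon)=O\Big(\delta^{-22}\min\{1+\Delta_\beta,\ \log n\}\,\log n\,\log\frac2\epsilon\Big).
\]
The hidden constant is absolute.
\end{theorem}

For fixed $\delta$, this is $O(\log^2n)$ on every graph and $O(\log n)$ when $\Delta_\beta$ is bounded. We have not optimised the exponents of $\delta$ or of the logarithms. The proof is in Section~\ref{sec:field}.

Theorem~\ref{thm:main} falls short of Peres' conjecture: the worst-case exponent is now known to lie between $1/4$ and $1$. An exponent below $1$ would have a static consequence. By the test function of Li and Sokal \cite{LS89}, the number of edges in the random cluster model has variance at most $m/(4\Gap(P))$. We do not know how to bound this variance by $n^{2-c}$, for any fixed $c>0$, on all cubic graphs at all temperatures. We also leave open whether $O(\log n)$ holds in Theorem~\ref{thm:field} for unbounded $\Delta_\beta$.

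\section{Preliminaries}

Logarithms are natural, and $O(\cdot)$ hides absolute constants. Put $J_e=\log\beta_e$ and $h_v=-\log\lambda_v$, and extend both additively to sets. For $X\subseteq E$, we write $X+e$ and $X-e$ for adding and removing an edge, $\oplus$ for symmetric difference, and $\odd(X)$ for the set of vertices of odd degree in $X$. The set $X$ is \emph{even} if $\odd(X)=\emptyset$.

The \emph{clusters} of $\omega\subseteq E$ are the vertex sets of the components of $(V,\omega)$. We write $E(C,C')$ for the edges of $G$ between $C$ and $C'$, and $\partial C=E(C,V\setminus C)$. Sums over $\{C,C'\}$ range over unordered pairs of distinct clusters with $E(C,C')\ne\emptyset$. A \emph{cluster function} is a function of $\omega$ that depends only on its partition into clusters. A \emph{percolation} with parameters $q\in[0,1]^E$ contains each edge $e$ independently with probability $q_e$.

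\subsection{The models and their couplings}
The Edwards--Sokal coupling \cite{ES88} is the distribution
\[
\Pr[\sigma,\omega]\propto\prod_{e=uv\in\omega}(\beta_e-1)\I[\sigma_u=\sigma_v]\prod_v\lambda_v^{\sigma_v}.
\]
Its marginals are $\mu$ and the weighted random cluster model
\[
\phi(\omega)\propto\prod_{e\in\omega}(\beta_e-1)\prod_{C}\big(1+e^{-h(C)}\big).
\]
Its two conditional distributions are the two halves of a Swendsen-Wang step. Hence $P$ is reversible and positive semidefinite. For a function $f$ of the spins, let $g(\omega)=\Ex[f(\sigma)\mid\omega]$. Then $g$ is a cluster function, and
\begin{equation}\label{eq:dirichlet}
\cE(f):=\langle f,(1-P)f\rangle_\mu=\Ex\big(f(\sigma)-g(\omega)\big)^2,\qquad\Gap(P)=\inf_f\frac{\cE(f)}{\Var_\mu f}.
\end{equation}
Given $\omega$, every cluster has spin $1$ with probability at most $1/2$. So for distinct clusters $C,C'$ and $e\in E(C,C')$,
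\begin{equation}\label{eq:merge}
\Pr[\sigma_C=\sigma_{C'}\mid\omega]\ge\tfrac12,\qquad g(\omega+e)=\Ex[f(\sigma)\mid\omega,\ \sigma_C=\sigma_{C'}].
\end{equation}
In particular,
\begin{equation}\label{eq:double}
f\ge0\quad\Longrightarrow\quad g(\omega+e)\le2g(\omega)\ \text{ for all }\omega\text{ and }e.
\end{equation}

Let $t_e=\frac{\beta_e-1}{\beta_e+1}$, $\eta_v=\frac{1-\lambda_v}{1+\lambda_v}$ and $w(X)=\prod_{e\in X}t_e$. The \emph{subgraph-world model} is
\[
\pi(X)=\frac{w(X)}{Z}\prod_{v\in\odd(X)}\eta_v,
\]
where $Z$ normalises. With zero field it is supported on even sets. Let $\xi$ be an independent percolation with parameters $t$. For \emph{every} $X\subseteq E$ and every function $g$ on $2^E$, define
\[
\bar g(X)=\Ex_\xi g(X\cup\xi).
\]
Directly from the definitions,
\begin{equation}\label{eq:joint}
w(X)\Pr[X\cup\xi=\omega]=\I[X\subseteq\omega]\Pr[\xi=\omega].
\end{equation}
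The first part of the next lemma is from \cite{GJ09,FGW23}. We include the short proof, which allows parallel edges.

\begin{lemma}\label{lem:GJ}
If $X\sim\pi$, then $X\cup\xi\sim\phi$. With zero field, for every $A\subseteq V$ and every $g\ge0$,
\begin{equation}\label{eq:sources}
\sum_{X:\,\odd(X)=A}w(X)\bar g(X)\le Z\Ex_\phi g.
\end{equation}
\end{lemma}

\begin{proof}
Let $\omega$ have $\kappa$ clusters. The number of $X\subseteq\omega$ with $\odd(X)=A$ is $2^{|\omega|-n+\kappa}$ if $A$ meets every cluster in an even number of vertices, and is $0$ otherwise. By \eqref{eq:joint}, the probability that $X\cup\xi=\omega$ is therefore proportional to
\[
\Pr[\xi=\omega]\,2^{|\omega|}\prod_C\Big(\prod_{v\in C}(1+\eta_v)+\prod_{v\in C}(1-\eta_v)\Big).
\]
This is proportional to $\phi(\omega)$, because $\frac{2t_e}{1-t_e}=\beta_e-1$ and $\frac{1-\eta_v}{1+\eta_v}=\lambda_v$. The count is largest for $A=\emptyset$, which gives \eqref{eq:sources}.
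\end{proof}

\subsection{Removing the fields}

\begin{lemma}\label{lem:ghost}
For every model on $n$ vertices there is a zero-field model on a simple graph with $n+1$ vertices, with Dirichlet form $\cE^+$, such that the following holds. For every $f$ there is a function $f^+$ of the new spins that has the same distribution as $f$ and satisfies $\cE^+(f^+)\le\cE(f)$.
\end{lemma}

\begin{proof}
Join a new vertex $o$ to each $v$ with $\lambda_v<1$ by an edge with parameter $1/\lambda_v$. Let $(\tau,\omega^+)$ be the Edwards--Sokal pair of this zero-field model. Put $\sigma_v=\I[\tau_v\ne\tau_o]$ and $\omega=\omega^+\cap E$. Then $(\sigma,\omega)$ is the Edwards--Sokal pair of the original model. For $f^+(\tau)=f(\sigma)$, we have $\Ex\Var(f(\sigma)\mid\omega^+)\le\Ex\Var(f(\sigma)\mid\omega)$.
\end{proof}

\subsection{Burn-in}
Call $\sigma$ \emph{likely} if $\mu(\sigma)\ge e^{-9n}$. The next lemma removes all dependence on the smallest probability of $\mu$.

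\begin{lemma}\label{lem:burn}
If $\DTV(P^s(\sigma,\cdot),\mu)\le\epsilon/2$ for every likely $\sigma$, then $\Tmix(P,\epsilon)\le s+O(\log n\log\frac2\epsilon)$.
\end{lemma}

\begin{proof}
We have $\mu(\sigma)\ge2^{-n}e^{-H(\sigma)}$, where $H(\sigma)$ is the total $J$-weight of the bichromatic edges plus $\sum_vh_v\sigma_v$.

Consider one step from $\sigma$. For a monochromatic edge $e$, let $a_e$ be the probability that its endpoints are not connected in $\omega-e$. The edge joins two distinct clusters with probability $e^{-J_e}a_e$, and it is a bridge of $\omega$ with probability $(1-e^{-J_e})a_e$. There are fewer than $n$ bridges, and $Je^{-J}\le1-e^{-J}$. So the monochromatic edges joining distinct clusters have expected $J$-weight at most $n$. (This is a form of the sampling lemma of \cite{KKT95}.)

Run the chain from any state. Call an edge \emph{stale} at time $t$ if it was bichromatic at all times $0,\dots,t$. By \eqref{eq:merge}, this has probability at most $2^{-t}$. Let $b_t$ be the expected $J$-weight of the edges that are bichromatic but not stale at time $t$. Then $b_0=0$, and \eqref{eq:merge} gives $b_{t+1}\le(b_t+n)/2$. Hence $b_t\le n$. For $t\ge1$, the field term of $H$ has expectation at most $\Ex\sum_Ch(C)e^{-h(C)}\le n$.

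At time $t_0=\lceil\log_2(2n^2)\rceil$, with probability at least $1/2$, no edge is stale and $H\le8n$. The state is then likely. Thus a likely state is visited within $t_0\lceil\log_2\frac2\epsilon\rceil$ steps, except with probability $\epsilon/2$. Apply the strong Markov property at the first visit.
\end{proof}

\section{Cluster functions of independent percolation}\label{sec:perc}

In this section $\omega$ is a percolation with arbitrary parameters $q\in[0,1]^E$. Let $g$ be a cluster function and put $\nabla_eg(\omega)=g(\omega+e)-g(\omega-e)$. This has the same value $\nabla_{C,C'}g$ for all $e\in E(C,C')$. Define
\[
\Gamma g(\omega)=\sum_{\{C,C'\}}(\nabla_{C,C'}g)^2.
\]

\begin{lemma}\label{lem:perc}
Every cluster function satisfies $\Var g\le O(\log^3n)\Ex\Gamma g$.
\end{lemma}

The Efron--Stein inequality would count the pair $\{C,C'\}$ once for each edge between $C$ and $C'$. We avoid this with the following second moment bound, which is related to the two-ghost inequality \cite{Hut20}.

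\begin{lemma}\label{lem:contact}
There is $L=O(\log^2n)$ such that for every $a\in\mathbb R^E$, the quantities $S(C,C')=\sum_{e\in E(C,C')}q_ea_e$ satisfy
\[
\Ex\sum_{\{C,C'\}}S(C,C')^2\le L\sum_eq_e(1-q_e)a_e^2.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:perc}]
Take $a_e=\Ex\nabla_eg$ and $Q=\sum_eq_e(1-q_e)a_e^2$. The gradient $\nabla_eg$ is independent of the state of $e$, and it vanishes if $e\notin\omega$ has both endpoints in one cluster. Hence
\[
Q=\Ex\sum_eq_ea_e\I[e\notin\omega]\nabla_eg=\Ex\sum_{\{C,C'\}}S(C,C')\nabla_{C,C'}g\le\sqrt{LQ\Ex\Gamma g},
\]
by Cauchy--Schwarz and Lemma~\ref{lem:contact}. That is,
\begin{equation}\label{eq:levelone}
\sum_eq_e(1-q_e)(\Ex\nabla_eg)^2\le L\Ex\Gamma g.
\end{equation}
Now reveal the edges in a uniformly random order, and let $\Lambda_i$ be the set of the first $i$ edges. Orthogonality of martingale increments gives
\[
\Var g=\sum_{i=0}^{m-1}\frac1{m-i}\Ex\sum_{e\notin\Lambda_i}q_e(1-q_e)\Ex[\nabla_eg\mid\Lambda_i,\omega\cap\Lambda_i]^2.
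\]
Given the revealed edges, $\omega$ is a percolation with parameters in $\{0,1\}$ on $\Lambda_i$. Applying \eqref{eq:levelone} to it yields $\Var g\le L(1+\log m)\Ex\Gamma g$.
\end{proof}

\subsection{Edges between distinct clusters}
The proof below uses a standard self-normalised martingale bound and the method of mixtures \cite{BT08,PKL04}. Both are derived in place.

\begin{proof}[Proof of Lemma~\ref{lem:contact}]
We may assume $a\ge0$. At the cost of a factor $2$, we may treat the edges with $q_e(1-q_e)\le n^{-2}$ separately from the others. Write $Q=\sum_eq_e(1-q_e)a_e^2$.

Suppose first that $a$ is supported on edges with $q_e(1-q_e)\le n^{-2}$. Then $\sum S(C,C')^2\le U^2$, where $U=\sum_eq_ea_e\I[e\notin\omega]$. We have $\Var U\le Q$, and $(\Ex U)^2\le mn^{-2}Q\le Q$ by Cauchy--Schwarz. So $\Ex U^2\le2Q$.

Now suppose that $a\ne0$ is supported on the other edges, and scale so that $Q=1$. Then $\sum_ea_e^2\le n^2$. Put
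\[
\zeta_e=a_e(\I[e\in\omega]-q_e),\qquad v_e=\zeta_e^2+\Ex\zeta_e^2,\qquad T=\sum_ev_e.
\]
Thus $\Ex T=2$ and $T\le2n^2$. The inequality $e^{x-x^2/2}\le1+x+x^2/2$ gives $\Ex e^{\theta\zeta_e-\theta^2v_e/2}\le1$ for all real $\theta$.

For $u\in V$ and $A\subseteq V$, let $C_u$ be the cluster of $u$ and let $C_A=\bigcup_{z\in A}C_z$. Let $T_u$ be the sum of $v_e$ over the edges touching $C_u$. Let $M(A,u)$ be the sum of $\zeta_e$ over the edges that touch $C_u$ but not $C_A$. Explore first $C_A$ and then $C_u$, querying one at a time all edges that touch them. The edges in $M(A,u)$ are exactly those queried in the second phase, and each is independent of the earlier queries. Therefore
\[
\Ex\exp\big(\theta M(A,u)-\theta^2T_u/2\big)\le1.
\]
Integrate over a centred Gaussian $\theta$ of variance $n$. Since $\sqrt{1+nT_u}\le2n^2$, we obtain
\[
\Ex\exp\Big(\frac{M(A,u)^2}{2(T_u+1/n)}\Big)\le2n^2.
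\]
Hence the random variable
\[
R=\sum_{A\subseteq V}\sum_{u\in V}n^{-|A|}\exp\Big(\frac{M(A,u)^2}{2(T_u+1/n)}\Big)
\]
satisfies $R\ge1$ and $\Ex R\le6n^3$. For every $k\ge1$, every $u$ and every $A$ with $|A|\le k$,
\begin{equation}\label{eq:M}
M(A,u)^2\le2k(T_u+1/n)\log(nR).
\end{equation}

Fix a cluster $C=C_u$, and list the other clusters so that $S(C,C_1)\ge S(C,C_2)\ge\cdots$. Let $A$ contain one vertex from each of $C_1,\dots,C_k$. The edges between $C$ and $C_A$ are absent from $\omega$, so
\[
kS(C,C_k)\le\sum_{j\le k}S(C,C_j)=M(A,u)-M(\emptyset,u).
\]
By \eqref{eq:M}, $S(C,C_k)^2\le8(T_u+1/n)\log(nR)/k$. Sum over $k$ and over $C$. Each edge touches at most two clusters, and each pair is counted twice, so
\[
\sum_{\{C,C'\}}S(C,C')^2\le4(1+\log n)(2T+1)\log(nR).
\]
Finally, $(2T+1)/5$ is a probability density bounded by $n^2$. Jensen's inequality under this density gives $\Ex[(2T+1)\log(nR)]\le5\log(6n^6)$.
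\end{proof}

\section{Variance decay of Swendsen-Wang dynamics}\label{sec:gap}

In this section the field is zero. Let $X\sim\pi$ and $\omega=X\cup\xi$. For a cluster function $g$, define
\[
\cL(g)=\Ex\Var(g(\omega)\mid X)=\Ex\big(g(\omega)-\bar g(X)\big)^2.
\]

\begin{lemma}\label{lem:compare}
If $g(\omega)=\Ex[f(\sigma)\mid\omega]$, then $\cL(g)\le O(\log^3n)\,\cE(f)$.
\end{lemma}

\begin{proof}
Given $X$, the set $\omega$ is a percolation. So Lemmas~\ref{lem:perc} and~\ref{lem:GJ} give $\cL(g)\le O(\log^3n)\Ex_\phi\Gamma g$. Given $\omega$, the signs $s_C=(-1)^{\sigma_C}$ are independent and uniform. By \eqref{eq:merge}, $\nabla_{C,C'}g=\Ex[f(\sigma)s_Cs_{C'}\mid\omega]$. The products $s_Cs_{C'}$ are orthonormal and have mean zero. Bessel's inequality gives $\Gamma g\le\Var(f(\sigma)\mid\omega)$, and \eqref{eq:dirichlet} finishes the proof.
\end{proof}

The main lemma of this section is stated for sets with up to two odd vertices, as Section~\ref{sec:mix} needs this generality.

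\begin{lemma}\label{lem:flip}
For each even set $D$, fix a family $\mathcal R(D)$ of disjoint subsets of $D$, each with at most two odd vertices. Let $X,Y\sim\pi$ be independent. Then every cluster function $g$ satisfies
\[
\Ex\sum_{\rho\in\mathcal R(X\oplus Y)}\big(\bar g(X\oplus\rho)-\bar g(X)\big)^2\le2(1+\log n)\,n\,\cL(g).
\]
If all sets in the families are even, the right side can be replaced by $n\cL(g)$.
\end{lemma}

\begin{proof}[Proof of the spectral gap bound in Theorem~\ref{thm:main}]
By Lemma~\ref{lem:ghost}, we may assume zero field. Let $g=\Ex[f\mid\omega]$. Lemma~\ref{lem:flip} with $\mathcal R(D)=\{D\}$ gives $2\Var_\pi\bar g\le n\cL(g)$. Hence
\[
\Var_\mu f=\cE(f)+\cL(g)+\Var_\pi\bar g\le\cE(f)+(1+n/2)\cL(g)\le O(n\log^3n)\,\cE(f).\qedhere
\]
\end{proof}

To prove Lemma~\ref{lem:flip}, define for each vertex $b$
\[
\cW_b=\sum_{e\in E}\sum_{v\in e}\ \sum_{\substack{X'\subseteq E-e\\ \odd(X')=\{b\}\oplus\{v\}}}\frac{w(X')}{Z}\,t_e\big(\bar g(X'+e)-\bar g(X')\big)^2.
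\]
We first prove the lemma with $\sum_b\cW_b$ in place of $n\cL(g)$. Then we show that $\cW_b\le\cL(g)$ for every $b$.

\subsection{Unwinding paths and cycles}
Decompose each $\rho\in\mathcal R(D)$ into edge-disjoint simple cycles and at most one simple path. Call these the \emph{strands} of $D$. They are edge-disjoint and depend only on $D$. Orient each cycle.

For a vertex $b$ and an edge $e$ of a strand $\gamma$, let $\gamma[b,e]$ be the arc of $\gamma$ that starts at $b$ and ends with $e$. On a cycle, the arc follows the orientation. Define
\[
\cH_\gamma(X)=\sum_{b\in V(\gamma)}\sum_{e\in\gamma}\big(\bar g(X\oplus\gamma[b,e])-\bar g(X\oplus(\gamma[b,e]-e))\big)^2.
\]
We claim that, summing over the strands of $D=X\oplus Y$,
\begin{equation}\label{eq:encode}
\Ex\sum_\gamma\cH_\gamma(X)\le\sum_b\cW_b.
\end{equation}
Fix $b$ and consider a term $(X,Y,\gamma,e)$. Let $\alpha$ be whichever of $\gamma[b,e]$ and $\gamma[b,e]-e$ makes $X'=X\oplus\alpha$ avoid $e$. Write $e=uv$, where $\alpha$ ends at $v$. As $e\in D$, the set $Y\oplus\alpha$ contains $e$. Put $Y'=(Y\oplus\alpha)-e$. Then
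\[
\odd(X')=\{b\}\oplus\{v\},\qquad\odd(Y')=\{b\}\oplus\{u\},\qquad w(X)w(Y)=t_e\,w(X')w(Y').
\]
The tuple $(e,v,X',Y')$ determines $D=X'\oplus(Y'+e)$, then $\gamma$ and $\alpha$, and then $X$ and $Y$. By \eqref{eq:sources} with the constant function $1$, the sum of $w(Y')$ over all possible $Y'$ is at most $Z$. This proves \eqref{eq:encode}.

Suppose $\gamma$ is a cycle of length $\ell$. Telescope around it from $b$ and apply Cauchy--Schwarz, which costs a factor $\ell$. Averaging over the $\ell$ choices of $b$ gives
\begin{equation}\label{eq:cycle}
\big(\bar g(X\oplus\gamma)-\bar g(X)\big)^2\le\cH_\gamma(X).
\end{equation}

Suppose $\gamma$ is a path with vertices $0,\dots,\ell$. For $i\le j$, let $u(i,j)$ be the value of $\bar g$ after flipping the arc from $i$ to $j$ in $X$. Then $\cH_\gamma(X)$ is the sum of the squared increments of $u$ over the edges of this triangular grid, and $u(i,i)=\bar g(X)$. We use the P\'olya urn flow. Start at $(0,\ell)$. After $s$ steps, move from $(i,j)$ to $(i+1,j)$ with probability $(i+1)/(s+2)$, and to $(i,j-1)$ otherwise. By induction, the position after $s$ steps is uniform on $s+1$ points. So step $s+1$ uses any given grid edge with probability at most $1/(s+1)$. The squares of these probabilities sum to at most $\sum_{s<\ell}1/(s+1)\le1+\log n$. Telescoping along the walk, taking expectations and applying Cauchy--Schwarz gives
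\begin{equation}\label{eq:path}
\big(\bar g(X\oplus\gamma)-\bar g(X)\big)^2\le(1+\log n)\cH_\gamma(X).
\end{equation}

Given $D$, the probability of an even set $X$ is proportional to $w(X\setminus D)^2$. It is therefore invariant under flipping any cycle in $D$. Let $\kappa$ be the union of the cycles $\gamma_1,\dots,\gamma_r$ of $\rho$. For a function $\chi$ on $\mathbb Z_2^r$ and a uniform point $z$, Enflo's inequality says
\[
\Ex\big(\chi(z+\mathbf1)-\chi(z)\big)^2\le\sum_{i=1}^r\Ex\big(\chi(z+\mathbf e_i)-\chi(z)\big)^2.
\]
Indeed, the two sides equal $4\sum_{|I|\text{ odd}}\hat\chi(I)^2$ and $4\sum_I|I|\hat\chi(I)^2$. Applying this on each orbit of the cycle flips and using \eqref{eq:cycle}, we get
\[
\Ex\big[(\bar g(X\oplus\kappa)-\bar g(X))^2\mid D\big]\le\sum_{i=1}^r\Ex[\cH_{\gamma_i}(X)\mid D].
\]
If $\rho$ also has a path, flip it after $\kappa$ and use \eqref{eq:path}, noting that $X\oplus\kappa$ has the same conditional law as $X$. Combining the two flips costs a factor $2$. Together with \eqref{eq:encode}, this gives both bounds of Lemma~\ref{lem:flip} with $\sum_b\cW_b$ in place of $n\cL(g)$.

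\subsection{One martingale for each starting vertex}
The next lemma completes the proof of Lemma~\ref{lem:flip}.

\begin{lemma}\label{lem:root}
For every cluster function $g$ and every $b\in V$, we have $\cW_b\le\cL(g)$.
\end{lemma}

\begin{proof}
Let $X\sim\pi$ and $\omega=X\cup\xi$. Explore $\omega$ from $b$ as follows. Keep a set of reached vertices, initially $\{b\}$. While some unqueried edge has exactly one reached endpoint, query the first such edge in a fixed order. If it is in $\omega$, its other endpoint becomes reached. The queried edges that are in $\omega$ form a tree, and the exploration does not look at $X$.

Let $\mathcal F_e$ be generated by $X$ and the queries made before $e$, or by $X$ and all queries if $e$ is never queried. Put $a_e=\Ex[\nabla_eg(\omega)\mid\mathcal F_e]$. Consider the martingale of conditional expectations of $g(\omega)$ given $X$ and the queries so far. When an edge $e\notin X$ is queried, it moves by $(\I[e\in\omega]-t_e)a_e$. Therefore
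\begin{equation}\label{eq:bessel}
\sum_et_e(1-t_e)\Ex\big[\I[e\text{ is queried},\ e\notin X]\,a_e^2\big]\le\cL(g).
\end{equation}

Fix $e=uv$. Let $\mathcal A$ be the event that $e$ is queried with $v$ as its reached endpoint. On $\mathcal A$, let $\alpha$ be the tree path from $b$ to $v$ at that time. It is contained in $\omega-e$.

Let $X'\subseteq E-e$ satisfy $\odd(X')=\{b\}\oplus\{v\}$, so that $X'$ connects $b$ to $v$. Suppose $\omega\supseteq X'$ and $\nabla_eg(\omega)\ne0$. As $g$ is a cluster function, the cluster of $b$ in $\omega-e$ contains $v$ but not $u$. So $\mathcal A$ occurs.

Define the event $\mathcal B_{X'}=\mathcal A\cap\{X\oplus\alpha=X'\}$, which lies in $\mathcal F_e$. By \eqref{eq:joint}, every pair $(X,\omega)$ with $X\subseteq\omega$ even has a probability that depends only on $\omega$. For $\omega\in\mathcal A$, the set $X'\oplus\alpha$ is even, and it lies in $\omega$ exactly when $X'$ does. Hence, for every fixed $\omega_0$,
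\[
\Pr[\mathcal B_{X'},\ \omega=\omega_0]=\I[\omega_0\in\mathcal A]\,\frac{w(X')}Z\Pr[X'\cup\xi=\omega_0].
\]
It follows that
\[
\Pr[\mathcal B_{X'}]\le\frac{w(X')}Z\qquad\text{and}\qquad\frac{w(X')}Z\Ex_\xi\nabla_eg(X'\cup\xi)=\Ex\big[\I[\mathcal B_{X'}]\,a_e\big].
\]
Also $\bar g(X'+e)-\bar g(X')=(1-t_e)\Ex_\xi\nabla_eg(X'\cup\xi)$. Cauchy--Schwarz now gives
\[
\frac{w(X')}Z\,t_e\big(\bar g(X'+e)-\bar g(X')\big)^2\le t_e(1-t_e)\Ex\big[\I[\mathcal B_{X'}]\,a_e^2\big].
\]
As $v\in e$ and $X'$ vary, the events $\mathcal B_{X'}$ are disjoint, and each implies that $e$ is queried and $e\notin X$. Sum over $e$, $v$ and $X'$, and apply \eqref{eq:bessel}.
\end{proof}

\section{Rapid mixing of Swendsen-Wang dynamics}\label{sec:mix}

The following lemma says that the chain leaves small sets faster than the spectral gap guarantees.

\begin{lemma}\label{lem:small}
Let $f\ge0$ satisfy $\Ex_\mu f^2=1$ and $\mu(f>0)\le e^{-k}$. Then
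\[
\min\{k,n\}\le O(\log n)+O(n\log^6n)\,\cE(f).
\]
\end{lemma}

We deduce the mixing time by the spectral profile argument of Goel, Montenegro and Tetali \cite{GMT06}.

\begin{proof}[Proof of the mixing time bound in Theorem~\ref{thm:main}]
Start from a likely state. Let $f_t$ be the density at time $t$ with respect to $\mu$, and let $I_t=\Ex_\mu f_t^2$. Then $I_t\le I_0\le e^{9n}$. Since $P$ is positive semidefinite,
\[
I_t-I_{t+1}=\langle f_t,(1-P^2)f_t\rangle_\mu\ge\cE(f_t).
\]
Put $f=(f_t-I_t/4)_+$. Then $\cE(f)\le\cE(f_t)$ and $\mu(f>0)\le4/I_t$. Also $f^2\ge f_t^2-f_tI_t/2$, so $\Ex_\mu f^2\ge I_t/2$.

Apply Lemma~\ref{lem:small} to the normalised $f$ with $k=\log(I_t/4)\le9n$. It gives absolute constants $c_1,c_2>0$ such that, whenever $\log I_t\ge c_1\log n$,
\[
\log I_{t+1}\le\Big(1-\frac{c_2}{n\log^6n}\Big)\log I_t.
\]
So $I_t\le n^{c_1}$ after $O(n\log^7n)$ steps. Each further step multiplies $I_t-1$ by at most $1-\Gap(P)$, and the total variation distance is at most $\sqrt{I_t-1}$. Thus $O(n\log^3n\log\frac{2n}\epsilon)$ more steps reduce the distance to $\epsilon/2$. Lemma~\ref{lem:burn} completes the proof.
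\end{proof}

\subsection{Proof of Lemma~\ref{lem:small}}
By Lemma~\ref{lem:ghost}, we may assume zero field. Let $g=\Ex[f\mid\omega]$ and $\psi=\bar g$.

The idea is to sample $X$ from $\pi$ tilted by $\psi^2$, sample $Y\sim\pi$, and cut $X\oplus Y$ into $r$ consecutive pieces. Suppose no single piece, flipped in $X$, reduces $\psi$ by much. Then we can generate $Y$ by splicing $r$ samples from the tilted measure, with probability at least $\psi(X)^2\pi(Y)n^{-O(r)}$. Probabilities sum to one, so $\psi(X)^2\le n^{O(r)}$. Lemma~\ref{lem:flip} will bound the number of pieces needed.

\medskip\noindent\textbf{Step 1: the tilted measure.}
Couple $X\sim\pi$, $\omega=X\cup\xi$ and $\sigma$, drawing $\sigma$ from its conditional law given $\omega$. Then $\|f(\sigma)-\psi(X)\|_2\le\sqrt{\cE(f)}+\sqrt{\cL(g)}$. If the right side exceeds $1/10$, Lemma~\ref{lem:compare} gives $\cE(f)=\Omega(\log^{-3}n)$, and we are done. So assume that it does not. Then $\Ex_\pi\psi^2\ge0.81$, and
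\[
\Ex_\pi\big[\psi^2\,\I[\psi^2\le e^k/100]\big]\le\Ex\big[\psi(X)^2\I[f(\sigma)=0]\big]+\frac{e^k}{100}\,\mu(f>0)\le0.02.
\]
From now on, let $X\sim\nu$ and $Y\sim\pi$ be independent, where $\nu\propto\psi^2\pi$. We have $\nu\le2\psi^2\pi$, and
\begin{equation}\label{eq:ev1}
\Pr[\psi(X)^2\le e^k/100]\le0.1.
\end{equation}

Give each $z\subseteq E$ with at most two odd vertices the mass $w(z)\psi(z)^2$, and give every other set mass $0$. For a partial assignment of the edges, let $\Phi(\cdot)$ be the total mass of the sets that agree with it. Let $\Phi_0$ be the total mass of all sets. Jensen's inequality gives $\psi^2\le\overline{g^2}$, and $\Ex_\phi g^2\le1$. So \eqref{eq:sources} yields
\begin{equation}\label{eq:mass}
\Phi_0\le n^2Z.
\end{equation}

\medskip\noindent\textbf{Step 2: an adaptive order.}
We query all edges, asking whether they belong to $D=X\oplus Y$, with the help of a walker. Fix orders on $V$ and $E$.
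\begin{itemize}
\item If the walker is idle, query the first unqueried edge. If it is in $D$, the walker starts at its smaller endpoint and crosses it.
\item If the walker is at $v$, query the first unqueried edge at $v$. If it is in $D$, the walker crosses it.
\item The walker becomes idle when it returns to its starting vertex, or when there is no unqueried edge at its position.
\end{itemize}
This defines an order $e_1,\dots,e_m$ for every $D\subseteq E$, in which each edge is determined by the previous answers. For even $D$ the walker never gets stuck. The edges of $D$ then appear as a concatenation of closed trails.

For $0\le s<s'\le m$, write $\Lambda=\{e_1,\dots,e_s\}$, $U=\{e_{s+1},\dots,e_{s'}\}$ and $\rho=D\cap U$. Call the window $(s,s']$ \emph{good} if $\rho$ has at most two odd vertices and $\psi(X\oplus\rho)\ge\psi(X)/2$. Put $\alpha=1/(20n^6)$. We claim that, except with probability $0.1$, every good window satisfies
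\begin{equation}\label{eq:window}
\Phi(X|_\Lambda,Y|_U)\ge\alpha\,\frac{w(Y\cap U)}{w(X\cap U)}\,\Phi(X|_{\Lambda\cup U}).
\end{equation}

To see this, fix $Y$, $s$ and $s'$. The first $s'$ answers partition the choices of $X$ into subcubes. On each subcube, $\Lambda$, $U$, $\rho$ and both sides of \eqref{eq:window} are constant, and $\Phi(X|_{\Lambda\cup U})$ is the mass of the subcube.

Consider the even sets $z$ in the subcube for which the window is good. Flipping $\rho$ maps them injectively to sets counted in $\Phi(X|_\Lambda,Y|_U)$. It multiplies $w$ by $w(Y\cap U)/w(X\cap U)$, and $\psi^2$ by at least $1/4$. So if \eqref{eq:window} fails, these sets carry at most a fraction $4\alpha$ of the mass of the subcube. Summing over the subcubes and using \eqref{eq:mass}, the window is good and violates \eqref{eq:window} with probability at most $8\alpha n^2$. There are at most $m^2\le n^4/4$ windows, which proves the claim.

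\medskip\noindent\textbf{Step 3: cutting into few windows.}
For even $D\neq\emptyset$, build a binary tree with root $D$. A node made of several whole trails is split by halving its list of trails. A node within one trail is split by halving its list of edges. The leaves are single edges. The tree depends only on $D$ and has depth $O(\log n)$. Every node has at most two odd vertices, and nodes of the same depth are disjoint.

Call a node $\rho$ \emph{bad} if $\psi(X\oplus\rho)<\psi(X)/2$. Let $B$ be the number of bad nodes, with $B=0$ if $D=\emptyset$. A bad node satisfies $\psi(X)^2\le4(\psi(X\oplus\rho)-\psi(X))^2$. Use $\nu\le2\psi^2\pi$, and apply Lemma~\ref{lem:flip} at each depth. With Lemma~\ref{lem:compare}, this gives
\begin{equation}\label{eq:B}
\Ex B\le O(n\log^2n)\,\cL(g)\le O(n\log^5n)\,\cE(f).
\end{equation}
By \eqref{eq:double}, $\psi(X)\le2\psi(X-e)$. So every bad leaf is an edge of $Y\setminus X$.

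Starting from the root, split bad nodes until only bad leaves and nodes that are not bad remain. This partitions $D$ into at most $B+1$ consecutive parts. Accordingly we can choose
\[
0=s_0<s_1<\dots<s_r=m,\qquad r\le2B+3,
\]
so that each window $(s_{j-1},s_j]$ is good or consists of a single edge of $Y\setminus X$. Here we give each bad leaf its own window, and note that a window with no edge of $D$ is good.

\medskip\noindent\textbf{Step 4: splicing.}
Fix $X$ with $\nu(X)>0$ and any sequence $\mathbf s=(s_0,\dots,s_r)$ increasing from $0$ to $m$. Generate a random subset of $E$ by answering the queries of Step 2 one window at a time. Before window $j$, the set $\Lambda_{j-1}$ of queried edges is known. With probability $1/2$, draw $z$ in proportion to its mass, conditioned on agreeing with $X$ on $\Lambda_{j-1}$. Otherwise draw $z$ uniformly from $2^E$. Copy the states of the edges queried in window $j$ from $z$.

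Writing $U_j=\Lambda_j\setminus\Lambda_{j-1}$, the outcome is $Y$ with probability
\[
Q_{\mathbf s}(Y)=\prod_{j=1}^r\Big(\frac12\cdot\frac{\Phi(X|_{\Lambda_{j-1}},Y|_{U_j})}{\Phi(X|_{\Lambda_{j-1}})}+\frac12\cdot2^{-|U_j|}\Big).
\]
There are at most $m^{r-1}$ sequences with $r$ windows. So $Q=\sum_{\mathbf s}(2m)^{-r}Q_{\mathbf s}$ has total mass at most $1$. Since $Y\sim\pi$ is independent of $X$, Markov's inequality gives
\begin{equation}\label{eq:ev4}
\Pr[Q(Y)>10\pi(Y)]\le0.1.
\end{equation}

By \eqref{eq:ev1}, Step 2, Markov's inequality for $B$, and \eqref{eq:ev4}, there is a pair $(X,Y)$ with all of the following properties: $\psi(X)^2>e^k/100$, every good window satisfies \eqref{eq:window}, $B\le10\Ex B$, and $Q(Y)\le10\pi(Y)$. Take the sequence $\mathbf s$ from Step 3 for this pair. The $j$th factor of $Q_{\mathbf s}(Y)$ is at least
\[
\frac\alpha2\cdot\frac{w(Y\cap U_j)}{w(X\cap U_j)}\cdot\frac{\Phi(X|_{\Lambda_j})}{\Phi(X|_{\Lambda_{j-1}})}.
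\]
For a good window this is \eqref{eq:window}. For a single edge of $Y\setminus X$, the factor is at least $1/4$ and the last two ratios are at most $1$. The product telescopes, so
\[
10\,\frac{w(Y)}Z\ge Q(Y)\ge\Big(\frac\alpha{4m}\Big)^r\frac{w(Y)}{w(X)}\cdot\frac{w(X)\psi(X)^2}{\Phi_0}.
\]
By \eqref{eq:mass}, $e^k/100<\psi(X)^2\le10n^2(4m/\alpha)^r$. As $r\le20\Ex B+3$, we conclude that $k\le O(\log n)(1+\Ex B)$. Together with \eqref{eq:B}, this proves Lemma~\ref{lem:small}.\qed

\section{Entropy decay with external fields}\label{sec:field}

In this section $\lambda_v\le1-\delta$ for all $v$. Put $\eta=\delta/2$, so that $\eta_v\ge\eta$ and $h_v\ge\delta$.

Replace each edge $e$ by $\lceil J_e\rceil$ parallel edges that share its coupling $J_e$ equally. This changes neither $\mu$, nor $P$, nor $\Delta_\beta$. We may thus assume that $t_e\le J_e/2\le1/2$. The graph is now a multigraph, and no estimate below depends on its number of edges $m$. We write $\Ent U=\Ex[U\log U]-\Ex U\log\Ex U$.

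\begin{lemma}\label{lem:entropy}
There is $1\le K=O(\delta^{-21})$ such that every distribution $\nu$ on $\{0,1\}^V$ satisfies
\[
\KL{\nu P}\mu\le K\theta\big(\KL\nu\mu-\KL{\nu P}\mu\big)+K\alpha
\]
in each of the following cases:
\begin{enumerate}
\item $\alpha=0$ and $\theta=1+\Delta_\beta$;
\item $0<\alpha\le1$ and $\theta=4\log(n/\alpha)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:field}]
Start from a likely state, and let $x_t$ be the divergence from $\mu$ at time $t$. Then $x_0\le9n$, and Lemma~\ref{lem:entropy} gives
\[
x_{t+1}-K\alpha\le\frac{K\theta}{1+K\theta}(x_t-K\alpha).
\]
In case (2), take $\alpha=1/(100K)$, so that $\theta=O(\delta^{-1}\log n)$. In either case $x_t\le1/50$ after $O(K\theta\log n)$ steps. By Pinsker's inequality, the total variation distance is then below $1/8$. Lemma~\ref{lem:burn}, applied to the original graph, gives $\Tmix(P,1/4)=O(K\theta\log n)$. Finally, $\Tmix(P,\epsilon)\le\lceil\log_2\frac1\epsilon\rceil\Tmix(P,1/4)$; see \cite[Section 4.5]{LP17}.
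\end{proof}

\subsection{An entropy bound for the random cluster model}
For $g\ge0$, define
\[
\cS(g)=\sum_et_e\Ex_\phi\big(\sqrt{g(\omega+e)}-\sqrt{g(\omega)}\big)^2.
\]

\begin{lemma}\label{lem:LSI}
If $g\ge0$ and $g(\omega+e)\le2g(\omega)$ for all $\omega$ and $e$, then $\Ent_\phi g\le O(\delta^{-20})\,\cS(g)$.
\end{lemma}

The proof combines two known ideas. Chen and Zhang \cite{CZ23} use the fields to stop a path of disagreements, and \cite{CFJ25} derive entropy bounds from flows between conditional distributions.

\begin{proof}
Let $U$ equal $u_1$ with probability $q$ and $u_0$ otherwise, where $0\le u_1\le\kappa u_0$ and $\kappa\ge1$. From $\Ent U\le\Var U/\Ex U$ and $\Ex U\ge(1-q)u_0$, we get
\begin{equation}\label{eq:twopoint}
\Ent U\le\frac{4\kappa}{1-q}\cdot q(1-q)(\sqrt{u_1}-\sqrt{u_0})^2.
\end{equation}
By Lemma~\ref{lem:GJ}, $\Ent_\phi g=\Ex\Ent(g(X\cup\xi)\mid X)+\Ent_\pi F$, where $F=\bar g$. Entropy tensorises over the product measure of $\xi$. So \eqref{eq:twopoint} bounds the first term by $16\cS(g)$.

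For the second term, let $\pi'$ be $\pi$ conditioned on the states of a set $\Lambda$ of edges. For $e\notin\Lambda$, put $q_e=\pi'(e\in X)$. Let $F_{e,1}$ and $F_{e,0}$ be the means of $F$ under $\pi'$ given $e\in X$ and $e\notin X$, respectively. Adding $e$ multiplies the weight of a set by a factor in $[t_e\eta^2,t_e\eta^{-2}]$, and $F(X+e)\le2F(X)$. Hence
\begin{equation}\label{eq:marginal}
q_e\le t_e\eta^{-2},\qquad\frac1{1-q_e}\le2\eta^{-2},\qquad F_{e,1}\le2\eta^{-4}F_{e,0}.
\end{equation}
We claim that
\begin{equation}\label{eq:flow}
\sum_{e\notin\Lambda}q_e(1-q_e)\big(\sqrt{F_{e,1}}-\sqrt{F_{e,0}}\big)^2\le12\eta^{-14}\sum_{e\notin\Lambda}t_e\Ex_{\pi'}\big(\sqrt{F(X+e)}-\sqrt{F(X)}\big)^2.
\end{equation}

Assume this for now. Reveal the edges of $X$ in a uniformly random order. Apply the chain rule for entropy, and then \eqref{eq:twopoint}, \eqref{eq:marginal} and \eqref{eq:flow}. After $i$ steps the next edge is uniform among the $m-i$ unrevealed ones, and a given edge is unrevealed with probability $(m-i)/m$. Thus
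\[
\Ent_\pi F\le192\eta^{-20}\sum_{i=0}^{m-1}\frac1{m-i}\cdot\frac{m-i}m\sum_et_e\Ex_\pi\big(\sqrt{F(X+e)}-\sqrt{F(X)}\big)^2\le192\eta^{-20}\cS(g).
\]
The last step uses the inequality
\begin{equation}\label{eq:hell}
\big(\sqrt{\Ex U}-\sqrt{\Ex U'}\big)^2\le\Ex\big(\sqrt U-\sqrt{U'}\big)^2
\end{equation}
with the expectation over $\xi$.

It remains to prove \eqref{eq:flow}. For every $D\subseteq E$, fix a decomposition into edge-disjoint oriented simple cycles and simple paths, with all endpoints of the paths in $\odd(D)$. To obtain one, remove cycles until a forest is left, and then repeatedly remove a path between two leaves. A \emph{segment} of $D$ is a run of consecutive edges in one of these paths or cycles. A whole cycle counts once for each starting vertex. Each edge lies in at most $\ell$ segments of length $\ell$.

Let $X,Y\sim\pi'$ be independent and put $D=X\oplus Y$. Let $j_v$ be the number of the sets $X,Y$ in which $v$ has even degree. Mark each vertex $v$ independently with probability $\eta_v^{j_v}\ge\eta^2$. Cut the paths and cycles of $D$ at the marked vertices, and call the resulting segments \emph{pieces}. An unmarked cycle is one piece, with a fixed starting vertex. Given $X$ and $Y$, a segment of length $\ell$ is a piece with probability at most $(1-\eta^2)^{\ell-1}$.

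In the joint weight of $X$, $Y$ and the marks, a marked vertex contributes $\eta_v^2$ whatever $j_v$ is. An unmarked vertex contributes a factor that depends only on $j_v$. Flipping a piece in both $X$ and $Y$ changes nothing at the vertices if the piece is closed. Otherwise it replaces $j_v$ by $2-j_v$ at the two ends. An unmarked end lies in $\odd(D)$, and so has $j_v=1$. Hence flipping the piece $\gamma_e$ that contains $e$ is a weight-preserving involution on the event $e\in D$.

The event $e\in X\setminus Y$ has probability $q_e(1-q_e)$. On it, $X$ has law $\pi'(\cdot\mid e\in X)$, and by the involution $X\oplus\gamma_e$ has law $\pi'(\cdot\mid e\notin X)$. By \eqref{eq:hell}, the left side of \eqref{eq:flow} is at most
\[
\Ex\sum_{\text{pieces }\gamma}|\gamma|\big(\sqrt{F(X\oplus\gamma)}-\sqrt{F(X)}\big)^2.
\]
Flip $\gamma$ one edge at a time and apply Cauchy--Schwarz. This gives the upper bound
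\[
\sum_{X,Y}\pi'(X)\pi'(Y)\sum_{\text{segments }\gamma}|\gamma|^2(1-\eta^2)^{|\gamma|-1}\sum_{e\in\gamma}\big(\sqrt{F(X'+e)}-\sqrt{F(X')}\big)^2.
\]
Here $X'$ is the set just before or just after the flip of $e$, whichever avoids $e$.

Put $Y'=X'\oplus D$, which contains $e$. Parities have changed at no more than two vertices, so $\pi'(X)\pi'(Y)\le\eta^{-4}\pi'(X')\pi'(Y')$. The map $(X,Y,\gamma,e)\mapsto(X',Y',\gamma,e)$ is at most two-to-one. The sum over $\gamma\ni e$ contributes at most $\sum_\ell\ell^3(1-\eta^2)^{\ell-1}\le6\eta^{-8}$. The sum over $Y'$ contributes $q_e\le t_e\eta^{-2}$. This proves \eqref{eq:flow}.
\end{proof}

\subsection{Comparing with the two halves of a Swendsen-Wang step}
We use the following refinement of Pinsker's inequality, due to Ordentlich and Weinberger \cite{OW05}. For $0<r<1/2$ and $0\le a\le1$,
\begin{equation}\label{eq:OW}
\KL{\mathrm{Ber}(a)}{\mathrm{Ber}(r)}\ge\frac{\log((1-r)/r)}{1-2r}\,(a-r)^2.
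\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:entropy}]
Let $\sigma\sim\nu$, and let $\sigma\to\omega\to\sigma'$ be one step of the chain. Expectations refer to this process. The law of $\omega$ is $g\phi$, where $g$ is the conditional expectation of $\nu/\mu$ given $\omega$ in the Edwards--Sokal coupling. Let $\nu_\omega$ and $\mu_\omega$ be the laws of $\sigma$ and $\sigma'$ given $\omega$. Define
\[
D_1=\KL\nu\mu-\Ent_\phi g,\qquad D_2=\Ent_\phi g-\KL{\nu P}\mu.
\]
By the chain rule, $D_1=\Ex\KL{\nu_\omega}{\mu_\omega}$. Likewise, $D_2$ is the expected divergence of the law of $\omega$ given $\sigma'$ from the percolation that keeps each edge $e$ monochromatic in $\sigma'$ with probability $1-e^{-J_e}$.

For two clusters of $\omega$, put $d_{C,C'}=\nu_\omega(\sigma_C=\sigma_{C'})-\mu_\omega(\sigma_C=\sigma_{C'})$. By \eqref{eq:merge}, $|g(\omega+e)/g(\omega)-1|\le2|d_{C,C'}|$ for $e\in E(C,C')$ whenever $g(\omega)>0$. If $g(\omega)=0$, then $g(\omega+e)=0$ by \eqref{eq:double}. Using $(\sqrt x-1)^2\le(x-1)^2$ and $t_e\le J_e/2$, we get
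\begin{equation}\label{eq:S1}
\cS(g)\le2\Ex\sum_{\{C,C'\}}J(E(C,C'))\,d_{C,C'}^2.
\end{equation}

Under $\mu_\omega$, the cluster spins are independent with means $r_C=1/(1+e^{h(C)})$. As in Marton's argument \cite{Mar96}, couple $\nu_\omega$ with $\mu_\omega$ one cluster at a time, optimally at each step. Let $a_C$ be the conditional mean of $\sigma_C$ under $\nu_\omega$ given the earlier clusters. The two spins of $C$ differ with probability $p_C=\Ex_{\nu_\omega}|a_C-r_C|$. The chain rule, \eqref{eq:OW} and Jensen's inequality give
\[
\KL{\nu_\omega}{\mu_\omega}\ge\sum_Ch(C)p_C^2\ge\delta\sum_C|C|p_C^2.
\]
Also $|d_{C,C'}|\le p_C+p_{C'}$. Put $R=\sum_C(J(\partial C)-\theta|C|)_+$. Then \eqref{eq:S1} yields
\begin{equation}\label{eq:S2}
\cS(g)\le4\Ex\sum_CJ(\partial C)p_C^2\le\frac{4\theta}\delta D_1+4\Ex R.
\end{equation}

In case (1), $R=0$. In case (2), we claim that $\Ex R\le4D_2+8\alpha$. Let $J'(\partial C)$ be the weight of the edges of $\partial C$ that are monochromatic in $\sigma'$, and let $R'=\sum_C(J'(\partial C)-\theta|C|/2)_+$. By \eqref{eq:merge} and Jensen's inequality, $\Ex[R'\mid\omega]\ge R/2$.

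Fix $\sigma'$ and let $\omega$ be the percolation on its monochromatic edges. A given family $\mathcal C$ of disjoint vertex sets consists of clusters with probability at most $\exp(-\frac12\sum_{C\in\mathcal C}J'(\partial C))$. Sum over the possible families of clusters that contribute to $R'$. Under this percolation we obtain
\[
\Ex e^{R'/2}\le\sum_{\mathcal C}\prod_{C\in\mathcal C}e^{-\theta|C|/4}\le\exp\Big(\sum_{\emptyset\ne C\subseteq V}(\alpha/n)^{|C|}\Big)\le e^{2\alpha}.
\]
The variational inequality $\Ex_{\tau}U\le\KL{\tau}{\tau'}+\log\Ex_{\tau'}e^U$ now gives $\Ex R'/2\le D_2+2\alpha$ for the actual process. This proves the claim.

By \eqref{eq:double}, Lemma~\ref{lem:LSI} applies to $g$. Since $\theta\ge1$, combining it with \eqref{eq:S2} gives
\[
\KL{\nu P}\mu\le\Ent_\phi g\le O(\delta^{-21})\big(\theta(D_1+D_2)+\alpha\big).
\]
Finally, $D_1+D_2=\KL\nu\mu-\KL{\nu P}\mu$.
\end{proof}

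\end{document}
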